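\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=26mm]{geometry}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\vp}{\varphi}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\ti}[1]{\widetilde{#1}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}{Claim}[thm]
\newtheorem{ithm}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

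\begin{document}

\title{\Large\bf Subalgebras of rank one lattice vertex algebras\\[1.5mm]
realizing the Haagerup--Izumi fusion rules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every positive integer $n$, we construct a strongly rational vertex
operator algebra of central charge $1-6n$ and effective central charge $1$,
and classify its irreducible modules. These are the parabolic $W$-algebras
predicted by Flohr. If $n=\nu^2$ with $\nu\ge3$ odd, then the module category
is, up to a pointed factor of rank $2$, the Drinfeld center of a non-unitary
fusion category with the Haagerup--Izumi fusion rules for $\BZ_\nu$.
\end{abstract}

\section{Introduction.}

In \cite{Fl}, Flohr predicted a series of rational conformal field theories of
central charge $1-6n$ and effective central charge $1$. Their chiral algebras,
the parabolic $W$-algebras $\mathcal W(2,2n)$, should be generated in weights
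$2$ and $2n$, and for even $n$ they should have an extension
$\mathcal W(2,3n/4)$. His evidence was a modular invariant family of candidate
characters, together with small examples found by solving Jacobi identities
(see \cite{E+}), such as the following:
\[
\begin{array}{c||c|c|c|c|c}
n & 2 & 3 & 4 & 6 & 8\\ \hline
\text{Central charge} & -11 & -17 & -23 & -35 & -47\\ \hline
\text{Algebra} & \mathcal W(2,4) & \mathcal W(2,6) & \mathcal W(2,3)
 & \mathcal W(2,9/2) & \mathcal W(2,6)
\end{array}
\]
Some of the smallest members coincide with known minimal models. To our
knowledge, neither existence nor rationality has been proved for general $n$.
(For rational vertex operator algebras of central charge $1$ itself, see
\cite{GR}.)

The series is related to a second problem. The Haagerup subfactor \cite{AH}
gives a fusion category whose fusion rules are the case $\nu=3$ of
\begin{equation}\tag{HI}\label{eq:HI}
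\rho g=g^{-1}\rho\quad(g\in\BZ_\nu),\qquad
\rho^2=1+\sum_{g\in\BZ_\nu}g\rho,
\end{equation}
where the $2\nu$ simple objects are $g$ and $g\rho$. Izumi \cite{I1} studied
these rules, and also the near-group rules
\begin{equation}\tag{NG}\label{eq:NG}
g\rho=\rho g=\rho\quad(g\in\BZ_n),\qquad \rho^2=\sum_{g\in\BZ_n}g+n\rho .
\end{equation}
Evans and Gannon \cite{EG1,EG2,EG3} raised the problem of realizing the centers
of such categories, unitary or not, by vertex operator algebras (VOAs). Gang,
Kim and Lee \cite{GKL} proposed characters for a non-unitary realization, which
have the same form as Flohr's. We know of no earlier construction of a VOA
which realizes \eqref{eq:HI} for any $\nu\ge3$.

We prove Flohr's prediction for all $n$, and deduce such a realization. Call a
VOA \emph{strongly rational} if it is simple, self-dual, of CFT type,
$C_2$-cofinite and rational. Put
\[
\chi_{N,a}(\tau):=\frac{1}{\eta(\tau)}\sum_{b\equiv a\ (\mathrm{mod}\ 2N)}q^{b^2/4N},
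\qquad q=e^{2\pi i\tau}.
\]

\begin{ithm}[Theorems \ref{thm:3} and \ref{thm:4}]\label{ithm1}
For every $n\ge1$, there is a strongly rational VOA $W(n)$ of central charge
$1-6n$ which is strongly generated by its conformal vector and a primary vector
of weight $2n$. It has exactly $2n+6$ irreducible modules, with characters
\[
\tfrac12(\chi_{n,n}\pm\chi_{n+4,n+4}),\qquad
\tfrac12(\chi_{n,0}\pm\chi_{n+4,0}),\qquad
\chi_{N,a}\quad(N\in\{n,n+4\},\ 0<a<N).
\]
\end{ithm}

\begin{ithm}[Theorem \ref{thm:5}]\label{ithm2}
Let $n$ be odd. Then $\Rep W(n)\cong\CP\boxtimes\CZ$, where $\CP$ is pointed of
rank $2$, and the following hold.
\begin{enumerate}
\item[\rm(1)] The product of $\CZ$ with a pointed modular category is the
center of a spherical fusion category with fusion rules \eqref{eq:NG}.
\item[\rm(2)] If $n=\nu^2$ with $\nu\ge3$, then $\CZ$ is the center of a
spherical fusion category $\CH_\nu$ with fusion rules \eqref{eq:HI}.
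\end{enumerate}
\end{ithm}

Thus the Haagerup fusion rules arise from a VOA of central charge $-53$
generated in weights $2$ and $18$. The category $\CH_\nu$ is not unitary, and
its associator on $\BZ_\nu$ is nontrivial, as in the twisted case of
\cite{EG1}; see \cite{I2} for unitary categories of this twisted kind. We do
not construct a unitary VOA for the Haagerup subfactor itself. The new point in
Theorem~\ref{ithm2} is the realization by a VOA; we claim no priority for the
abstract existence of categories with these fusion rules.Our strategy has a parallel in the work of Ishii, Sagaki and Shimakura \cite{ISS} on
$\BZ_3$-orbifolds of Niemeier lattice VOAs. They identify a simple current
extension without computing its product: they let zero modes act on the lowest
weight spaces of its summands, and then use the automorphism defined by the
grading. We likewise study $W(n)$ through a $\BZ_2$-graded extension. The
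grading automorphism transfers $C_2$-cofiniteness from the extension to $W(n)$.
The role of the Cartan subalgebra in \cite{ISS} is played by $L_0$, whose
eigenvalues on lowest weight spaces are forced to come from one of two rank one
lattices. Three ideas are borrowed. The decomposition of $W(n)$ under
the Virasoro algebra is Flohr's. Our conformal vector is, for $n=1$, that of
Bershtein, Feigin and Litvinov \cite{BFL}. Singular vectors were used for a
similar purpose by Adamovi\'c and Milas \cite{AM}.

In \S\ref{sec:2}, we collect known results. In \S\ref{sec:3}, we construct
$W(n)$ inside a lattice vertex algebra and show that it is $C_2$-cofinite. In
\S\ref{sec:4}, we classify its modules; the regular and singular cases are
treated in \S\ref{ss:reg} and \S\ref{ss:sing}, respectively.
Theorem~\ref{ithm2} is proved in \S\ref{sec:5}.

\paragraph{List of Notation.}
\begin{center}\small
\begin{tabular}{p{24mm}p{116mm}}
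$c,\ h,\ t$ & $c=1-6n$, $h=3n/4$, and $t>1$ with $t+t^{-1}=n+2$.\\
$N$ & one of the integers $n$ and $n+4$.\\
$\Delta_N(a)$ & the number $a^2/4N-n/4$, for $a\in\BZ$.\\
$X_r$ & the irreducible Virasoro module of central charge $c$ and lowest
weight $h_r=n(r^2-1)/4$, for $r\ge1$.\\
$\vp[j]$ & the mode of $\vp$ which raises weights by $j$.\\
$o(u)$ & the mode of $u$ which preserves weights.\\
$\ol M$ & the fusion product of $M$ with a given simple current.
\end{tabular}
\end{center}

\section{Review.}\label{sec:2}

A module is graded by finite-dimensional generalized eigenspaces of $L_0$, with
weights bounded below. A \emph{primary vector} is a nonzero homogeneous vector
killed by $L_k$ for all $k>0$; it need not be an eigenvector of $L_0$.

\subsection{$C_2$-cofinite VOAs.}

\begin{thm}\label{thm:C2}
Let $A$ be a simple, self-dual, $C_2$-cofinite VOA of CFT type.
\begin{enumerate}
\item[\rm(1)] {\rm\cite{M3,CKLR}} If $\sigma$ is an automorphism of order $2$,
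then $A^\sigma$ is simple and $C_2$-cofinite, and the $(-1)$-eigenspace of
$\sigma$ is a simple current for $A^\sigma$.
\item[\rm(2)] {\rm\cite{H2}} The $A$-modules have finite length and form a
braided tensor category, in which intertwining operators satisfy convergence
and associativity. If all modules are semisimple, then $A$ is rational.
\item[\rm(3)] {\rm\cite{M1}} For a module $M$, the function $\ch M(-1/\tau)$ is
a finite sum of terms $\tau^sq^rf(q)$, with $s\in\BZ_{\ge0}$, $r\in\BQ$, and
$f$ holomorphic near $0$.
\end{enumerate}
\end{thm}

\subsection{Virasoro modules of central charge $1-6n$.}\label{ss:vir}

We have $c=13-6t-6t^{-1}$. As $n(n+4)$ is not a square, $t$ is irrational, and
\begin{equation}\label{eq:irr}
\Delta_n(a)=\Delta_{n+4}(a')\quad\text{only if}\quad a=a'=0.
\end{equation}
The Kac weight $h_{r,s}$ is rational only for $r=s$, and
$h_{r,r}=h_r=\Delta_n(rn)$. Hence a Verma module of rational lowest weight is
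irreducible unless this weight is some $h_r$. In that case it has length $2$,
and its submodule is the Verma module of weight
$h_r+r^2=\Delta_{n+4}(r(n+4))$. Every Virasoro module is the direct sum of its
block components. The blocks which meet $\BQ$ are the pairs $\{h_r,h_r+r^2\}$
and singletons. See \cite{IK} for these facts.

In the Verma module of weight $h=h_2$, the singular vector is obtained by
applying
\begin{equation}\label{eq:sing}
\Xi:=L_{-1}^4-2(n+2)L_{-2}L_{-1}^2+n(n+4)L_{-2}^2-2(n-1)L_{-3}L_{-1}-3nL_{-4}.
\end{equation}

The image of an intertwining operator of two $C_1$-cofinite modules is
$C_1$-cofinite \cite{M2}. For irrational $t$, such modules are semisimple and
have the fusion rules of $\mathfrak{sl}_2\times\mathfrak{sl}_2$ \cite{CJORY}.
This gives the following.

\begin{lem}\label{lem:fus}
The image of an intertwining operator from $X_r\times X_s$ to a module with
rational weights is a sum of copies of the $X_u$ with $|r-s|<u<r+s$ and
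$u\equiv r+s-1\pmod 2$.
\end{lem}

\subsection{Lattice vertex algebras.}\label{ss:lat}

Let $K=\BZ\gamma$ with $\langle\gamma,\gamma\rangle=2n$. For $k\in\BZ$, put
$e(k):=e^{k\gamma/2}$, and let $F(k)$ be the Fock space generated by $e(k)$.
The sum of the $F(k)$ with $k$ even is the lattice vertex algebra $V^0:=V_K$,
and the sum with $k$ odd is its simple current $V^1:=V_{K+\gamma/2}$. The
intertwining operators between them map $F(k)\times F(k')$ to $F(k+k')$, and
the leading term on $e(k)$, $e(k')$ is a nonzero multiple of
$z^{nkk'/2}e(k+k')$; see \cite{DL}.

The conformal vector
$\omega^0:=\frac1{4n}\gamma(-1)^2\vac+\frac12\gamma(-2)\vac$ has central charge
$c$, and $e(k)$ has weight $n((k-1)^2-1)/4$. As a Virasoro module, $F(1+r)$ is
a Verma module for $r\ge0$. For $r\ge1$, its contragredient $F(1-r)$ has socle
$X_r$, generated by $e(1-r)$; see \cite{IK}.

\subsection{Simple currents of order two.}\label{ss:sc}

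Let $A$ be either $V_K$, graded as above, or a VOA as in
Theorem~\ref{thm:C2}. Let $J$ be a simple current with $J\boxtimes J\cong A$,
and let $\vp\in J$ have weight $h$. For an $A$-module $M$, put
$\ol M:=J\boxtimes M$. Then $\vp$ defines an operator $\vp(z)$ on
$M\oplus\ol M$ which interchanges the summands. The monodromy of $J$ with $M$
has square $1$. Hence no logarithms occur, and
\[
\vp(z)=\sum_{j\in h+\frac12\BZ}\vp[j]\,z^{j-h},\qquad [L_0,\vp[j]]=j\,\vp[j].
\]
After decomposing $M$ under the monodromy, we may assume that on $M$ the index
$j$ runs over one coset of $\BZ$. Define $u_k\in A_k$ and $\Gamma(y)$ by
\[
z^{2h}\vp(z)\vp=\sum_{k\ge0}u_kz^k,\qquad
\Gamma(y):=(1-y)^{2h}\sum_j\vp[-j]\,\vp[j]\,y^{j-h}.
\]

\begin{lem}\label{lem:Gamma}
On each weight space of $M$ or $\ol M$, the series $\Gamma(y)$ is a Laurent
polynomial in $y^{1/2}$, and $\Gamma(y^{-1})=\pm\Gamma(y)$. Up to a nonzero
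constant, its Taylor expansion at $y=1$ is $\sum_ko(u_k)(y^{-1}-1)^k$.
\end{lem}

\begin{proof}
Put $u(z)=\sum u_kz^k$. By associativity, $(z-w)^{2h}\vp(z)\vp(w)$ continues
analytically to a nonzero multiple of $Y(u(z-w),w)$. Its weight preserving part
is $\Gamma(w/z)$, which gives the Taylor expansion. Thus $\Gamma$ is holomorphic
at $y=1$, and its only other singular points are $0$ and $\infty$. Skew-symmetry
gives $u(z)=\pm e^{zL_{-1}}u(-z)$, and hence $\Gamma(y^{-1})=\pm\Gamma(y)$.
Since $\Gamma$ is meromorphic in $y^{1/2}$ at $0$, it is so at $\infty$ as well.
\end{proof}

We will often use the following consequence of the Vandermonde determinant.
\begin{equation}\label{eq:vdm}
\parbox{0.8\textwidth}{A finite sum $\sum c_ey^e$, whose exponents lie in one
coset of $\BZ$ and satisfy $|e|<n$, is determined by its Taylor coefficients of
order less than $2n$ at $y=1$.}
\end{equation}

\section{Construction of $W(n)$.}\label{sec:3}

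\subsection{Main result of \S\ref{sec:3}.}

Put $E:=e^\gamma$ and $\omega:=\omega^0+L_{-1}^2E$. Write
$Y(E,z)=\sum E_mz^{-m}$. The modes of $\omega$ are
\[
L_m=L_m^0+m(m+1)E_m .
\]
Since $[L^0_m,E_k]=-(m+k)E_{m+k}$ and $[E_m,E_k]=0$, they satisfy the Virasoro
relations with central charge $c$. Also $L_0=L_0^0$ and $L_{-1}=L_{-1}^0$. From
now on we use the conformal vector $\omega$. The subspaces
$F^{\ge k}:=\bigoplus_{i\ge k}F(i)$ are Virasoro submodules, and the successive
quotients are the Virasoro modules $F(k)$ of \S\ref{ss:lat}.

Let $W=W(n)$ (resp., $J$) be the sum of all Virasoro submodules of $V^0$
(resp., $V^1$) isomorphic to some $X_r$. By Lemma~\ref{lem:fus}, $W$ is a
subVOA of $V_K$, and $J$ is a $W$-module.

\begin{thm}\label{thm:3}
\mbox{}
\begin{enumerate}
\item[\rm(1)] We have $W=\bigoplus_{r\ \mathrm{odd}}X_r$ and
$J=\bigoplus_{r\ \mathrm{even}}X_r$. The VOA $W$ is strongly generated by
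$\omega$ and a primary vector $\Phi_3$ of weight $2n$.
\item[\rm(2)] The VOA $W$ is simple, self-dual, of CFT type and $C_2$-cofinite,
and $J$ is a simple current with $J\boxtimes J\cong W$.
\end{enumerate}
\end{thm}

\subsection{Proof of Theorem \ref{thm:3}\,(1).}

\begin{lem}\label{lem:Phi}
For each $r\ge1$, the module $V^0\oplus V^1$ has exactly one submodule
isomorphic to $X_r$. It is generated by a primary vector
$\Phi_r\in e(1-r)+F^{\ge3-r}$. Moreover,
\begin{equation}\label{eq:lead}
\Phi_s[h_{r+s-1}-h_r]\,\Phi_r\in\BC^\times\Phi_{r+s-1}+\sum_{u<r+s-1}X_u .
\end{equation}
\end{lem}

\begin{proof}
The space $\Hom(X_r,F(k))$ is one-dimensional for $k=1-r$, and zero otherwise.
This proves uniqueness, and shows that $X_r\subset F^{\ge1-r}$ if it occurs.
Take $\Phi_1=\vac$.

The component of $V^1$ in the block $\{h,h+4\}$ is an extension of $F(-1)$ by
the Verma module $F(3)$. Lift $e(-1)$ to a vector $v$ of weight $h$ in this
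component; it is primary. Then $\Xi v$ lies in the Verma submodule, and is zero
or singular. It is therefore a multiple of $\Xi v'$, where $v'$ generates that
submodule. Subtracting a multiple of $v'$ from $v$, we obtain $\Phi_2$ with
$\Xi\Phi_2=0$.

Suppose that $\Phi_r$ and $\Phi_s$ exist. The left-hand side of \eqref{eq:lead}
has a nonzero component along $e(2-r-s)$. By Lemma~\ref{lem:fus}, it lies in a
sum of modules $X_u$ with $u\le r+s-1$, and those with $u<r+s-1$ are contained
in $F^{\ge4-r-s}$. Hence $\Phi_{r+s-1}$ exists and \eqref{eq:lead} holds.
Induction with $s=2$ gives all $\Phi_r$.
\end{proof}

Take $s=3$ in \eqref{eq:lead}. Since $h_{r+2}-h_r=n(r+1)\ge2n$, the mode which
occurs is $(\Phi_3)_{(k)}$ with $k\le-1$. By induction on $r$, the VOA $W$ is
strongly generated by $\omega$ and $\Phi_3$, which proves part (1). The same
induction and \eqref{eq:sing} show that the vectors $L_{-1}^i\Phi_2$, $i\le3$,
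span $J$ modulo $C_1(J)$. Hence $J$ is a $C_1$-cofinite $W$-module.

\subsection{Some technical lemmas.}

Put $\vp:=\Phi_2$, and use the notation of \S\ref{ss:sc} for $A=V_K$ and its
simple current $V^1$. By Lemmas~\ref{lem:fus} and \ref{lem:Phi},
\begin{equation}\label{eq:uk}
u_k\in X_1\quad(k<2n),\qquad u_{2n}\in\BC^\times\Phi_3+X_1 .
\end{equation}

\begin{lem}\label{lem:nonzero}
We have $\vp[-n/4]\,\vp[n/4]\,e(1)\ne0$, and $u_0$ is a nonzero multiple of
$\vac$.
\end{lem}

\begin{proof}
Put $m=e(1)$, which has weight $-n/4$, and $v=\vp[n/4]m$. The subspace of $V_K$
of weight $0$ has basis $\vac$, $E$. The coefficient of $\vac$ in $v$ is
nonzero, because $\vp\in e(-1)+F^{\ge1}$. From
$[L_1,\vp[j+1]]=(j+h)\vp[j]$, we get $nv=L_1\vp[n/4+1]m$. The subspace of
weight $1$ has basis $\gamma(-1)\vac$, $L_{-1}E$, and
\[
L_1\gamma(-1)\vac=-2n(\vac+2E),\qquad L_1L_{-1}E=0 .
\]
Hence $v$ is a nonzero multiple of $\vac+2E$. Now $\vp[-n/4]\vac=0$, while
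$\vp[-n/4]E$ is a nonzero multiple of $m$. This proves the first assertion.

It follows that $\Gamma(y)m\ne0$. Its exponents are at least $-n/2$, and so at
most $n/2$ by symmetry. If $u_0=0$, then the component of $\vp(z)\vp$ in $X_1$
vanishes, since a Virasoro intertwining operator is determined by its leading
coefficient. Then $u_k=0$ for all $k<2n$, which contradicts \eqref{eq:vdm}.
\end{proof}

\begin{lem}\label{lem:le}
For every nonzero vector $m$, there is $j\le h$ such that $\vp[j]m\ne0$.
\end{lem}

\begin{proof}
We have $\Gamma(1)m\ne0$ by Lemma~\ref{lem:nonzero}. By symmetry, the least
exponent of $\Gamma(y)m$ is at most $0$.
\end{proof}

Once Theorem~\ref{thm:3}\,(2) is proved, Lemma~\ref{lem:le} holds for all
$W$-modules, with the same proof.

\subsection{Proof of Theorem \ref{thm:3}\,(2).}

We first embed $W$ in a $\BZ_2$-graded VOA. Choose $p\in\{2,4,5,7\}$ with
$p\equiv n+2\pmod4$. Let $U$ be the Virasoro minimal model of type $(3,p)$, and
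$U'$ its simple current of lowest weight $(p-2)/4$, with primary vector $\xi$.
For $p=2$, this means $U=U'=\BC$.

The self-braiding of a simple current is the product of its twist and its
dimension. It equals $i^n$ for $V^1$, and $(-1)^ni^n$ for $U'$. The product is
$1$, so $(V^0\otimes U)\oplus(V^1\otimes U')$ is a vertex algebra \cite{CKL}.
Its subalgebra
\[
\ti W:=(W\otimes U)\oplus(J\otimes U')
\]
is a VOA of CFT type with $\ti W_1=0$.

\begin{prop}\label{prop:Wt}
The VOA $\ti W$ is simple and $C_2$-cofinite.
\end{prop}

\begin{proof}
A nonzero ideal is a sum of some of the summands $X_r\otimes U$ and
$X_r\otimes U'$. Let $r$ be the least index which occurs. If $r\ge2$, then
$\vp(z)\Phi_r$ has coefficients in $X_{r+1}$. Hence $\vp[j]\Phi_r=0$ for
$j<h_{r+1}-h_r=n(2r+1)/4$, contrary to Lemma~\ref{lem:le}. So $r=1$, and
$\ti W$ is simple.

Let $R_0$ be the image of $W\otimes U$ in the commutative algebra
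$R=\ti W/C_2(\ti W)$. Since $J\otimes U'$ is $C_1$-cofinite over $W\otimes U$,
the algebra $R$ is a finitely generated $R_0$-module. Also $R_0$ is generated by
$\omega$, $\Phi_3$, and the conformal vector of $U$, which is nilpotent. The
vector $(\Phi_3)_{(-1)}\Phi_3$ has weight $4n<h_5$, so it lies in
$X_1\oplus X_3$, and $\Phi_3^2\in\omega R_0$. It therefore suffices to show that
$\omega$ is nilpotent in $R_0$.

Let $\lambda:R_0\to\BC$ be an algebra homomorphism, and put
$a=\lambda(\omega)$ and $G(z)=\lambda(\vp(z)\vp)$. Since $\lambda$ kills the
vectors of positive weight in $U$, the series
$\lambda(Y(\vp\otimes\xi,z)(\vp\otimes\xi))$ is a nonzero multiple of
$z^{-(p-2)/2}G(z)$. It is a polynomial in $z^{-1}$, by the definition of $C_2$.
Thus $G$ is a finite sum of powers of $z$, and $G\ne0$ by
Lemma~\ref{lem:nonzero}. For $v\in X_2$ and $k\ge1$, we have
\[
\lambda(\vp(z)L_{-k}v)=
\bigl(a\,\delta_{k,2}-z^{1-k}\partial_z+(k-1)hz^{-k}\bigr)\lambda(\vp(z)v).
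\]
All terms in this operator except the first lower the degree in $z$. The
highest power of $z$ in the equation $\lambda(\vp(z)\Xi\vp)=0$ therefore gives
$n(n+4)a^2=0$. Hence $a=0$ for every $\lambda$, and $\omega$ is nilpotent.
\end{proof}

The VOAs $\ti W$ and $W$ are of CFT type and have no vectors of weight $1$, so
they are self-dual once they are simple \cite{Li}. Apply
Theorem~\ref{thm:C2}\,(1) to the automorphism defined by the $\BZ_2$-grading of
$\ti W$. It shows that $W\otimes U$ is simple and $C_2$-cofinite, with simple
current $J\otimes U'$. This proves Theorem~\ref{thm:3}\,(2).

\section{Modules over $W(n)$.}\label{sec:4}

\subsection{Main result of \S\ref{sec:4}.}

We now apply \S\ref{ss:sc} with $A=W$, so that $\ol M=J\boxtimes M$. Let $B$ be
the irreducible subquotient of the $W$-module $V^1$ in which $e(1)$ survives.

\begin{thm}\label{thm:4}
The VOA $W$ is rational. Its irreducible modules and their characters are given
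by the following table, in which $N\in\{n,n+4\}$ and $0<a<N$.
\[
\begin{array}{|c|c|}\hline
\text{\rm Module} & \text{\rm Character}\\ \hline\hline
W & (\chi_{n,n}-\chi_{n+4,n+4})/2\\ \hline
\ol B & (\chi_{n,n}+\chi_{n+4,n+4})/2\\ \hline
J & (\chi_{n,0}-\chi_{n+4,0})/2\\ \hline
B & (\chi_{n,0}+\chi_{n+4,0})/2\\ \hline
M_N(a) & \chi_{N,a}\\ \hline
\end{array}
\]
Moreover, $V^0\cong W\oplus\ol B$ and $V^1\cong J\oplus B$.
\end{thm}

\subsection{The action of $L_0$ on primary vectors.}

Define polynomials in $j$ and $x$ as follows, where $e=j-h$:
\begin{align*}
f(j,x)&:=\prod_{N\in\{n,\,n+4\}}
 \Bigl(\bigl(j-\tfrac N4\bigr)^2-N\bigl(x+\tfrac n4\bigr)\Bigr),\\
g(j,x)&:=-2(n+2)e(e-1)+n(n+4)(2x-2e+1)+2(n-1)e-3n .
\end{align*}
Substitution shows that
\begin{equation}\label{eq:g0}
g(n/4,-n/4)=0 .
\end{equation}

\begin{lem}\label{lem:ind}
Consider an intertwining operator without logarithms from $X_2\times P$ to $Q$,
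where $P$ and $Q$ are Virasoro modules. Let $m\in P$ be primary, and assume that
$\vp[i]m=0$ for all $i<j$. Then
\begin{align}
&\vp[j]\,f(j,L_0)m=0,\label{eq:ind0}\\
&\vp[j+1]\,f(j+1,L_0)m+L_{-1}\vp[j]\,g(j,L_0)m=0.\label{eq:ind1}
\end{align}
\end{lem}

\begin{proof}
Let $v\in X_2$ have weight $w$. Then $(L_{-1}v)[i]=(i-w)v[i]$. For $k\ge2$, the
Jacobi identity gives
\[
(L_{-k}v)[i]\,m=(-1)^k\Bigl(v[i]\bigl((k-1)L_0+w-i\bigr)m+L_{-1}v[i-1]m\Bigr)+\cdots,
\]
where the omitted terms are multiples of $L_{-l}v[i-l]m$ with $l\ge2$. They
vanish for $i\le j+1$. Apply these formulas to $\Xi\vp=0$. For $i=j$, we obtain
\eqref{eq:ind0} with the polynomial
\begin{multline*}
e(e-1)(e-2)(e-3)-2(n+2)(x+2-e)e(e-1)\\
+n(n+4)(x+2-e)(x-e)+2(n-1)(2x+1-e)e-3n(3x-e),
\end{multline*}
which equals $f(j,x)$. For $i=j+1$, the five monomials of $\Xi$ contribute $0$,
$e(e-1)$, $2x-2e+1$, $-e$ and $1$ to the coefficient of $L_{-1}\vp[j]$. This
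gives \eqref{eq:ind1}.
\end{proof}

Call the least $j$ with $\vp[j]m\ne0$ the \emph{leading index} of $m$. Suppose
that $m$ is primary of weight $x$, with leading index $j\in h+\frac12\BZ$. Then
$\vp[j]m$ is primary and $f(j,x)=0$. Hence there are $N$ and $a\in\BZ$ such that
\begin{equation}\label{eq:shift}
x=\Delta_N(a),\qquad j=\frac N4+\frac a2,\qquad x+j=\Delta_N(a+N).
\end{equation}
In particular, every Virasoro block which occurs in a $W$-module contains some
$\Delta_N(a)$, and all weights are at least $-n/4$.

If $N\nmid a$, we call the block $\{\Delta_N(a)\}$ \emph{regular of type}
$(N,a)$, where $a$ is taken modulo $2N$ and up to sign. The remaining blocks are
$\{\Delta_n(rn),\Delta_{n+4}(r(n+4))\}$ with $r\ge0$. We call them
\emph{singular}, of even or odd type according to the parity of $r$.

\begin{lem}\label{lem:type}
Every $W$-module $M$ is a direct sum of submodules, each of which has blocks of
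only one type. The functor $M\mapsto\ol M$ sends type $(N,a)$ to type $(N,a+N)$,
and interchanges the even and odd types.
\end{lem}

\begin{proof}
Let $P$ and $Q$ be block components of $M\oplus\ol M$, and suppose that the
component $X_2\times P\to Q$ of the intertwining operator is nonzero. Divide $P$
by the kernel of this operator, and choose a primary vector in the quotient.
Lemma~\ref{lem:ind} shows that $P$ and $Q$ are related by \eqref{eq:shift}. So
$\vp(z)$ changes types as stated, and $\vp(z)\vp(w)$ preserves them. By
associativity and \eqref{eq:uk}, so does $Y(\Phi_3,w)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:4}: regular case.}\label{ss:reg}

\begin{prop}\label{prop:reg}
Let $N\nmid a$. Every $W$-module of type $(N,a)$ is semisimple. There is at most
one irreducible module of this type, and its character is $\chi_{N,a}$.
\end{prop}

\begin{proof}
Let $M$ be of type $(N,a)$. Replacing $M$ by $\ol M$ if necessary, we may assume
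that $0<a\le N/2$. For $k\in\BZ$, put $x_k=\Delta_N(a+kN)$. Let $E_k$ be the
space of primary vectors of weight $x_k$ in $M$ if $k$ is even, and in $\ol M$
if $k$ is odd. These spaces generate $M\oplus\ol M$ under the Virasoro algebra.

\begin{claim}
The operator $L_0$ acts on $E_k$ as a scalar.
\end{claim}

\noindent{\it Proof.}
Let $m\in E_k$ and $m'=(L_0-x_k)m$. Compose $\vp(z)$ with the projection onto a
block component. By \eqref{eq:shift}, only the blocks $\{x_{k\pm1}\}$ can
contribute, and the only possible leading index is $j=x_{k\pm1}-x_k$. By
\eqref{eq:irr}, $x_k$ is a simple zero of $f(j,\cdot)$. So \eqref{eq:ind0} shows
that the projection of $\vp[j]m'$ vanishes. Hence $\vp(z)m'=0$, and $m'=0$ by
Lemma~\ref{lem:le}.

\medskip
Thus each block component is the tensor product of $E_k$ with an irreducible
Verma module, and $\vp(z)$ is determined by its leading coefficients
$\vp^\pm:E_k\to E_{k\pm1}$. Any family of subspaces of the $E_k$ which is stable
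under $\vp^\pm$ generates $W$-submodules of $M$ and $\ol M$, as in the proof of
Lemma~\ref{lem:type}. Put $A_k^\pm:=\vp^\mp\vp^\pm\in\End E_k$.

\begin{claim}\label{cl:A}
The operators $A_0^\pm$ are scalars. For $k>0$, we have
$A_k^+\in\BC+\BC A_k^-$ and $A_{-k}^-\in\BC+\BC A_{-k}^+$.
\end{claim}

\noindent{\it Proof.}
The component of $\Gamma(y)$ from $E_k$ to $E_k$ is
$A_k^+G^+(y)+A_k^-G^-(y)$, where $G^\pm$ is a scalar series with leading term
$y^{j_\pm-h}$, and $j_\pm=x_{k\pm1}-x_k$. By \eqref{eq:uk}, its Taylor
coefficients of order less than $2n$ are scalars.

Let $k>0$, and let $\lambda$ be a linear form on $\End E_k$ which kills $1$ and
$A_k^-$. Then $\lambda(A_k^+)G^+$ is a Laurent polynomial, symmetric up to sign,
which vanishes to order $2n$ at $y=1$. Since $j_+\ge0$, its exponents lie in
$[-h,h]$, and $h<n$. So $\lambda(A_k^+)=0$ by \eqref{eq:vdm}. The case of $-k$
is the same. For $k=0$, we have $j_+>j_-\ge0$, and the argument applies to every
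$\lambda$ which kills $1$.

\medskip
Call a family of subspaces $S_k\subset E_k$ a \emph{string} if it is stable
under $\vp^\pm$, and $\dim S_k$ is $1$ on a nonempty interval $I\subset\BZ$ and
$0$ elsewhere.

\begin{claim}\label{cl:string}
Every string has $I=\BZ$.
\end{claim}

\noindent{\it Proof.}
Otherwise, we obtain a nonzero $W$-module with character
$\eta^{-1}\sum_bq^{b^2/4N}$, where $b$ runs over a finite or one-sided
progression $b_0,b_0+2N,\dots$ with $N\nmid b_0$. Put $\tau=is$, and let
$s\downarrow0$. By the Euler--Maclaurin formula, the sum over $b$ is
$Cs^{-1/2}+C'+O(s)$. In the finite case, $C'$ is the number of terms. In the
infinite case, $C'=\frac12-b_0/2N$. In both cases $C'\ne0$. Hence the character
equals
\[
e^{\pi/12s}\bigl(C+C's^{1/2}+O(s)\bigr).
\]
The term $s^{1/2}$ contradicts Theorem~\ref{thm:C2}\,(3).

\medskip
Suppose that $M\ne0$ and $E_0=0$. Choose $k$ with $E_k\ne0$ and $|k|$ minimal.
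By Claim~\ref{cl:A}, a nonzero vector of $E_k$ generates a string with
$0\notin I$, which is impossible. Hence every nonzero module of type $(N,a)$ has
$E_0\ne0$.

By Claims~\ref{cl:A} and \ref{cl:string}, each nonzero $m\in E_0$ generates a
submodule $M(m)$ with character $\chi_{N,a}$, whose space $E_0$ is $\BC m$. It
is irreducible, because a nonzero submodule and a nonzero quotient both have
$E_0\ne0$. For the same reason, $M$ is the sum of the $M(m)$. Finally, if $M_1$
and $M_2$ are irreducible, then the submodule $M(m_1+m_2)$ of $M_1\oplus M_2$
projects isomorphically onto both.
\end{proof}

\subsection{Proof of Theorem \ref{thm:4}: singular case.}\label{ss:sing}

\begin{lem}\label{lem:top}
Let $m$ be a primary vector of weight $x$ in a module of singular type, with
leading index $j\ge0$. Then $(x,j)$ is one of
\[
(0,h),\qquad(-n/4,\,n/4),\qquad(-n/4,\,n/4+1).
\]
Moreover, $L_0m=xm$, and $o(\Phi_3)$ acts on $m$ by a scalar which depends only
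on $x$.
\end{lem}

\begin{proof}
In \eqref{eq:shift}, we have $a=rN$ and $j=N(1+2r)/4$ for some $r\in\BZ$. Since
$0\le j\le h$ by Lemma~\ref{lem:le}, we obtain the list.

Put $m'=(L_0-x)m$. If $m'\ne0$, then it also satisfies the assumptions, so it
suffices to show that $\vp[j]m'=0$ for each $j$ in the list. For each listed
pair, $x$ is a simple zero of $f(j,\cdot)$. If $x=0$, then \eqref{eq:ind0} gives
$\vp[h]m'=0$. If $x=-n/4$, then \eqref{eq:ind0} gives $\vp[n/4]m'=0$. By
\eqref{eq:g0}, the second term of \eqref{eq:ind1} for $j=n/4$ then vanishes, and
so $\vp[n/4+1]m'=0$. Hence $m'=0$.

The exponents of $\Gamma(y)m$ lie in $[-n/2,n/2]$, in a coset of $\BZ$
determined by $x$. By \eqref{eq:vdm} and \eqref{eq:uk}, $\Gamma(y)m$ is the
product of $m$ with a Laurent polynomial which, up to a constant, depends only
on $x$. Its Taylor coefficient of order $2n$ determines $o(\Phi_3)m$.
\end{proof}

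The Zhu algebra of $W$ is generated by $\omega$ and $\Phi_3$. Let $M$ be
irreducible of singular type. The lowest weight vectors of $M\oplus\ol M$
satisfy the assumptions of Lemma~\ref{lem:top}. Hence, by Zhu's correspondence
\cite{Z}, one of $M$ and $\ol M$ is isomorphic to $W$ or $B$. So the irreducible
modules of odd type are $W$ and $\ol B$, and those of even type are $J$ and $B$.

Let $m_B$ span the lowest weight space of $B$. The last paragraph of the above
proof applies both to $m_B$ and to $e(1)\in V^1$. Hence Lemma~\ref{lem:nonzero}
gives
\begin{equation}\label{eq:c0}
\vp[-n/4]\,\vp[n/4]\,m_B\in\BC^\times m_B .
\end{equation}
In particular, $\ol B$ has a nonzero vector of weight $0$. It is not isomorphic
to $W$, because $B\not\cong J$.

\begin{prop}\label{prop:sing}
Every $W$-module of singular type is semisimple.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:type}, it suffices to treat the odd type. The modules $W$ and
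$\ol B$ are self-dual, and self-extensions of $\ol B$ correspond to those of
$B$. So there are two cases.

\medskip\noindent{\bf Case 1.} Consider $0\to B\to P\to B\to0$. By
Lemma~\ref{lem:top}, the Zhu algebra acts by scalars on the two-dimensional
lowest weight space of $P$. Hence a lift of $m_B$ generates a complement to the
submodule $B$.

\medskip\noindent{\bf Case 2.} Consider $0\to M\to P\to W\to0$, where $M=W$ or
$\ol B$. Lift $\vac$ to a vector $v$ of weight $0$ in the block $\{0,1\}$. It is
primary, and its leading index is $-n/4$ or $h$ by \eqref{eq:shift}. The vector
$\vp[-n/4]v$ lies in $\ol M$ and has weight $-n/4$. It is zero if $M=W$. If
$M=\ol B$, then by \eqref{eq:c0} we can make it zero by subtracting from $v$ a
multiple of the primary vector $\vp[n/4]m_B$.

We may thus assume that $v$ has leading index $h$. Then $L_0v=0$ by
Lemma~\ref{lem:top}, and $\vp(z)v$ is a power series in $z$. Suppose that
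$w=L_{-1}v$ is nonzero. It is primary of weight $1$, and
$\vp(z)w=(L_{-1}-\partial_z)\vp(z)v$ is again a power series. By
Lemma~\ref{lem:le}, the leading index of $w$ is $h$. But $f(h,1)=3n(n+1)\ne0$,
which is a contradiction. Hence $L_{-1}v=0$. By \cite{Li}, the map
$u\mapsto u_{(-1)}v$ is a homomorphism $W\to P$, and it splits the sequence.
\end{proof}

\subsection{Proof of Theorem \ref{thm:4}: characters.}

By Propositions~\ref{prop:reg} and \ref{prop:sing} and
Theorem~\ref{thm:C2}\,(2), $W$ is rational. The module $V^1$ is of even type,
contains $X_2$ once, and has a one-dimensional space of weight $-n/4$. Hence
$V^1\cong J\oplus B$. The module $V^0$ is of odd type, contains $X_1$ once, and
has a two-dimensional space of weight $0$. Hence $V^0\cong W\oplus\ol B$. The
first four characters now follow from
\[
\ch X_r=\eta^{-1}\bigl(q^{nr^2/4}-q^{(n+4)r^2/4}\bigr),\qquad
\ch V^0=\chi_{n,n},\qquad \ch V^1=\chi_{n,0}.
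\]
The functions $\chi_{N,a}$ with $0\le a\le N$ are linearly independent by
\eqref{eq:irr}, and
\begin{equation}\label{eq:S}
\chi_{N,a}(-1/\tau)=\frac1{\sqrt{2N}}\sum_{b\ \mathrm{mod}\ 2N}
e^{\pi iab/N}\chi_{N,b}(\tau).
\end{equation}
So every $\chi_{N,a}$ with $0<a<N$ occurs in $\ch W(-1/\tau)$. This function is
a linear combination of irreducible characters \cite{Z}. Hence all the modules
$M_N(a)$ exist, and the proof of Theorem~\ref{thm:4} is complete.

\section{The category $\Rep W(n)$.}\label{sec:5}

\subsection{Review on extensions and fusion categories.}\label{ss:cat}

The category $\Rep W$ is modular, the Verlinde formula holds, and
$\dim M=S_{W,M}/S_{W,W}$; see \cite{H1}. A VOA $A$ which contains $W$ and has
the same conformal vector is a commutative algebra in $\Rep W$ with trivial
twist. Its local modules are its modules as a VOA \cite{HKL,CKM}.

Let $A$ be such an algebra in a modular category $\CC$. Assume that $A$ is
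simple, $\dim\Hom(1,A)=1$, and $\dim A\ne0$. By \cite{KO,DMNO}, the category
$\CC_A$ of all $A$-modules is a spherical fusion category of dimension
$\dim\CC/\dim A$. Induction $\CC\to\CC_A$ is a tensor functor which preserves
dimensions. The center of $\CC_A$ is $\CC\boxtimes(\CC_A^0)^{\rm rev}$, where
$\CC_A^0$ is the category of local modules.

We also need the following form of \cite[Theorem~2.13]{O}.

\begin{thm}\label{thm:O}
Assume that $\CC_A^0$ is trivial, and let $R$ be the complexified Grothendieck
ring of $\CC_A$. The irreducible representations $E$ of $R$ correspond
bijectively to the simple summands $X_E$ of $A$, and $\dim E$ is the
multiplicity of $X_E$. The coefficient of $1$ in $x\in R$ equals
\[
\sum_E\frac{\dim X_E}{\dim A}\,\mathrm{tr}_E(x).
\]
\end{thm}

\subsection{Main result of \S\ref{sec:5}.}

Let $n$ be odd. The monodromy of $J$ with itself is $e^{-4\pi ih}=-1$. So $W$
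and $J$ form a modular subcategory $\CP$, and $\Rep W\cong\CP\boxtimes\CZ$,
where $\CZ$ is the centralizer of $\CP$ \cite{Mu}. A module lies in $\CZ$ if and
only if the indices $j$ of $\vp(z)$ on it lie in $h+\BZ$. By \eqref{eq:shift},
the simple objects of $\CZ$ are $W$, $\ol B$, and the $M_N(a)$ with $a$ odd.

\begin{thm}\label{thm:5}
Let $n$ be odd.
\begin{enumerate}
\item[\rm(1)] The category $\CN:=\CZ_{V_K}$ has the fusion rules \eqref{eq:NG},
and its subcategory of local modules is pointed.
\item[\rm(2)] Let $n=\nu^2$ with $\nu\ge3$, and put $\alpha=\gamma/\nu$. Then
$\CH_\nu:=\CZ_{V_{\BZ\alpha}}$ has the fusion rules \eqref{eq:HI}, with
$\dim\rho=(\nu-\sqrt{\nu^2+4})/2$. Its center is $\CZ$.
\end{enumerate}
\end{thm}

The irreducible characters are linearly independent, so Theorem~\ref{thm:4} and
\eqref{eq:S} determine the matrix $S$, which is real. For odd $a$, we find
\begin{equation}\label{eq:dims}
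\begin{gathered}
\dim\ol B=t^{-1},\qquad\dim M_n(a)=1+t^{-1},\qquad\dim M_{n+4}(a)=t^{-1}-1,\\
\dim\CZ=n(1+t^{-1})^2 .
\end{gathered}
\end{equation}

\subsection{Proof of Theorem \ref{thm:5}\,(1).}

The algebra $V_K\cong W\oplus\ol B$ lies in $\CZ$ and has dimension $1+t^{-1}$.
Its local modules in $\Rep W$ form a pointed category with group
$K^*/K\cong\BZ_{2n}$. Removing the factor $\CP$, we get $n$ invertible objects
$V_{K+\lambda}$ of $\CN$, where $\lambda\in\BZ\gamma/n$.

Put $D=M_{n+4}(1)$. We compute the multiplicity of $D$ in $\ol B\boxtimes D$ by
the Verlinde formula. For $i=W$, $J$, $B$, $\ol B$, we have
$S_{D,i}^2=1/(2n+8)$, and $S_{\ol B,i}/S_{W,i}$ equals $t^{-1}$, $t^{-1}$, $t$,
$t$, respectively. For $i=M_{n+4}(a)$, this ratio is $-1$. For $i=M_n(a)$, we
have $S_{D,i}=0$. Since $\sum_iS_{D,i}^2=1$, the multiplicity is
\[
\frac{t+t^{-1}}{n+4}-\Bigl(1-\frac2{n+4}\Bigr)=0 .
\]
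Hence $\rho:=V_K\boxtimes D$ is simple in $\CN$. Its dimension $d=t^{-1}-1$
satisfies $d^2=nt^{-1}$, so it is not invertible. Since
$\dim\CN=n(1+t^{-1})=n+d^2$, there are no other simple objects. It follows that
$g\rho=\rho g=\rho$ and $\rho^2=\sum g+m\rho$ for some $m$. Taking dimensions
gives $m=n$.

\subsection{Proof of Theorem \ref{thm:5}\,(2).}

We have $\langle\alpha,\alpha\rangle=2$. The vertex algebra $A=V_{\BZ\alpha}$ is
a $\BZ_\nu$-graded simple current extension of $V_K$. With respect to $\omega$,
the vector $e^{k\alpha}$ has the integral weight
$k^2-\nu k=\Delta_n(n-2\nu k)$. Comparing characters, we obtain
\[
A\cong W\oplus\ol B\oplus\bigoplus_{k=1}^{(\nu-1)/2}M_n(n-2\nu k)^{\oplus2}.
\]
So $A$ lies in $\CZ$, and $\dim A=\nu(1+t^{-1})$. It has two irreducible local
modules in $\Rep W$, and hence only one in $\CZ$. By \S\ref{ss:cat}, the center
of $\CH_\nu$ is $\CZ$, and $\dim\CH_\nu=\nu(1+t^{-1})$. Inducing the invertible
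objects of $\CN$ gives the invertible objects $V_{\BZ\alpha+\lambda}$ of
$\CH_\nu$. They form a group $G\cong\BZ_\nu$.

Let $R$ be the complexified Grothendieck ring of $\CH_\nu$. By
Theorem~\ref{thm:O}, it has two irreducible representations of dimension $1$
and $(\nu-1)/2$ of dimension $2$. So $\CH_\nu$ has $2\nu$ simple objects. By
\eqref{eq:dims}, the coefficient $\dim X_E/\dim A$ is $1/\nu$ when $\dim E=2$.
The other two coefficients are positive and have sum $1/\nu$.

For a character $\psi$ of $G$, let $e_\psi\in\BC[G]\subset R$ be the associated
idempotent. The coefficient of $1$ in $e_\psi$ is $1/\nu$. Hence $e_\psi$ acts
nontrivially either in exactly the two representations of dimension $1$, or in
exactly one representation of dimension $2$, with rank $1$. The first
alternative holds for $\psi=1$, by the Frobenius--Perron character. By
orthogonality, the second holds for all $\psi\ne1$. Thus $\dim e_1R=2$, and
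$e_\psi$ is not central for $\psi\ne1$.

Since $\dim e_1R=2$, the group $G$ has two orbits on the simple objects under
left multiplication. So the objects outside $G$ form a free orbit
$\{g\rho\mid g\in G\}$, and $\rho g=\theta(g)\rho$ for an automorphism $\theta$
of $G$. Taking duals shows that $\theta^2=1$. If $\theta$ fixes $\psi$, then
$e_\psi$ is central, so $\psi=1$. As $\nu$ is odd, $\theta(g)=g^{-1}$.

If $\rho^*=g\rho$, then $\rho=\rho^*g^{-1}=g^2\rho$, so $g=1$. Hence
$\rho^2=1+\sum m_g\,g\rho$. Since $\rho^2$ commutes with $G$, all the $m_g$ are
equal to one integer $m\ge0$. Put $d=\dim\rho$. From
$\nu(1+d^2)=\dim\CH_\nu$, we get $d^2=t^{-1}$. From $d^2=1+m\nu d$, we get
\[
m^2\nu^2=(d-d^{-1})^2=t+t^{-1}-2=\nu^2 .
\]
Therefore $m=1$, and $d$ is the root of $d^2=1+\nu d$ with $|d|<1$. This proves
Theorem~\ref{thm:5}, and with it Theorem~\ref{ithm2}.

\begin{rem}
The center of the subcategory of $\CH_\nu$ generated by $G$ is $\CZ^0_{V_K}$,
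whose group of simple objects is cyclic of order $\nu^2$. So the associator on
$G$ is nontrivial. In particular, $\CH_3$ has the fusion rules of the Haagerup
category, but it is not a Galois conjugate of that category.
\end{rem}

\end{document}
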